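\documentclass[11pt]{amsart}

\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Oq}{\mathcal{O}_q}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Db}{\mathrm{D}^{\mathrm{b}}}
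\newcommand{\Kb}{\mathrm{K}^{\mathrm{b}}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\coker}{coker}

\begin{document}

\title{Cancellation of projective spaces in semiorthogonal decompositions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth complex projective variety and let $n\ge1$. We prove that $X\times\PP^n$ has a full exceptional collection only if $X$ has one. More generally, a semiorthogonal decomposition of $\Db(X\times\PP^n)$ into derived categories of varieties $Y$ with $H^1(\cO_Y)=H^0(T_Y)=0$ separates into $n+1$ decompositions of $\Db(X)$. In particular, for such $Y$, an equivalence $\Db(X\times\PP^n)\simeq\Db(Y\times\PP^n)$ implies $\Db(X)\simeq\Db(Y)$. The proof makes the embedding functors equivariant for quantum $\GL_{n+1}$ at a primitive $(n+1)$-st root of unity. Semisimplification of tilting modules then replaces $\PP^n$ by $n+1$ disjoint points.
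\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A sequence $E_1,\dots,E_r$ in the derived category $\Db(X)$ of a smooth projective variety is an \emph{exceptional collection} if $\Hom^\bullet(E_i,E_i)=\C$ for all $i$ and $\Hom^\bullet(E_j,E_i)=0$ for $j>i$. Such a collection is called \emph{full} when it generates $\Db(X)$. The theorems of Beilinson~\cite{Bei78} and Orlov~\cite{Orl92} decompose $\Db(X\times\PP^n)$ semiorthogonally into $n+1$ copies of $\Db(X)$. A full exceptional collection on $X$ therefore yields one on $X\times\PP^n$.

The cancellation problem asks for the converse. It is not a formal question, because an admissible subcategory of a category with a full exceptional collection need not contain any exceptional object. This happens in Kuznetsov's counterexample to the Jordan--H\"older property~\cite{Kuz13} and for Krah's phantom on a rational surface~\cite{Kra24}. Nor can one simply restrict to a fibre or push forward, since neither operation preserves exceptional objects. There are results in special situations. Pirozhkov~\cite{Pir23} controls decompositions of products in which one factor is stably indecomposable, for instance a curve of positive genus. For a surface $S$, Lin and Zhang~\cite[Corollary~11.8]{LZ26} deduce the rationality of $S$ from a full exceptional collection of line bundles $M_i\boxtimes\cO(a_i)$ on $S\times\PP^n$, under the assumption that at most $n+1$ members remain after deleting those whose class $M_i$ occurs exactly $n+1$ times. To our knowledge the cancellation problem was open in general, even for $n=1$.

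We solve it for all $X$ and $n$. The method also applies to components larger than an exceptional object, namely to the derived categories of varieties $Y$ with
\begin{equation}\label{eq:hyp}
H^1(Y,\cO_Y)=0\qquad\text{and}\qquad H^0(Y,T_Y)=0 .
\end{equation}
Examples are a point, K3 surfaces, cubic surfaces, and regular varieties of general type.

\begin{thmx}\label{thm:main}
Let $Y_1,\dots,Y_r$ satisfy~\eqref{eq:hyp}, and let $\Phi_j\colon\Db(Y_j)\to\Db(X\times\PP^n)$ be fully faithful functors whose images form a semiorthogonal sequence. Then there are a partition $\{1,\dots,r\}=J_0\sqcup\dots\sqcup J_n$, with possibly empty parts, and fully faithful functors $\Phi'_j\colon\Db(Y_j)\to\Db(X)$ with the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item For each $i$, the images of the $\Phi'_j$ with $j\in J_i$ are semiorthogonal in the given order.
\item If the images of the $\Phi_j$ generate $\Db(X\times\PP^n)$, then for each $i$ the images of the $\Phi'_j$ with $j\in J_i$ generate $\Db(X)$.
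\end{enumerate}
\end{thmx}

The case in which all $Y_j$ are points answers the question above.

\begin{corx}\label{cor:exc}
Let $X$ be a smooth projective variety and $n\ge1$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $X\times\PP^n$ has a full exceptional collection if and only if $X$ has one.
\item The same holds for full exceptional collections of line bundles.
\item The greatest length of an exceptional collection on $X\times\PP^n$ is $n+1$ times the greatest length of one on $X$.
\end{enumerate}
\end{corx}

\begin{corx}\label{cor:cancel}
Let $Y$ satisfy~\eqref{eq:hyp}. If $\Db(Y)$ embeds fully faithfully into $\Db(X\times\PP^n)$, then it embeds into $\Db(X)$. If $\Db(X\times\PP^n)\simeq\Db(Y\times\PP^n)$, then $\Db(X)\simeq\Db(Y)$.
\end{corx}

We can also remove the additional assumption from the result of Lin and Zhang.

\begin{corx}\label{cor:surface}
If $S$ is a smooth projective surface and $S\times\PP^n$ has a full exceptional collection of line bundles, then $S$ is rational.
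\end{corx}

By iteration, $\PP^n$ may be replaced in these corollaries by a product of projective spaces, with the evident change in Corollary~\ref{cor:exc}(c). For example, the derived category of a cubic surface embeds into that of no product of projective spaces. By contrast, every category with an enhancement and a full exceptional collection embeds into the derived category of an iterated projective bundle~\cite{Orl16}.

\subsection*{Roots of unity.}
Put $m=n+1$ and let $q$ be a primitive $m$-th root of unity. The element $\mathrm{diag}(1,q,\dots,q^n)$ has trace zero on $H^0(\PP^n,\cO(i))$ for $0<i<m$. So the equivariant Euler form, evaluated at this element, makes Beilinson's collection orthonormal. Polishchuk~\cite{Pol11} combined this observation with the equivariance of exceptional objects to constrain their classes in $K$-theory. We carry out a version of his evaluation on the level of categories. The idea of realizing such a vanishing by discarding modules over a Hopf algebra is familiar from the fusion categories of quantum groups~\cite{And92} and from Khovanov's hopfological algebra~\cite{Kho16}.

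\subsection*{Reduction to a lifting problem.}
The quantum group $\Oq$ of Dipper and Donkin~\cite{DD91} coacts on the ordinary, commutative coordinate ring of $\PP^n$. Discarding the negligible tilting comodules gives an exact functor $S$ from the equivariant derived category of $X\times\PP^n$ to $\Db(X)^m$. It preserves orthogonality and exceptionality. Theorem~\ref{thm:main} follows once the kernels of the $\Phi_j$ are known to be equivariant, and this is the content of the \emph{lifting criterion} (Theorem~\ref{thm:lift}).

\subsection*{Lifting.}
Rigid objects are invariant under connected algebraic groups; see~\cite{Pol11}, and~\cite{KO15} for semiorthogonal decompositions. We extend this to $\Oq$ by means of the quantum Frobenius morphism. Invariance produces a coalgebra $\Gamma$, a twisted form of $\Oq$, and an equivariant structure amounts to a grouplike element of $\Gamma$. We find one by comparing highest and lowest weights of $\Gamma$-comodules.

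\subsection*{Organization.}
Section~\ref{sec:prelim} recalls the quantum group and sets up the equivariant categories. In Section~\ref{sec:reduction} we construct $S$ and deduce the results above from the lifting criterion. Section~\ref{sec:twists} proves invariance, Section~\ref{sec:coalgebra} studies $\Gamma$, and Section~\ref{sec:proof} proves the criterion.

\subsection*{Conventions.}
Varieties are connected, smooth and projective over $\C$. Functors between triangulated categories are exact and $\C$-linear. We write $\Hom^\bullet(A,B)=\bigoplus_i\Hom(A,B[i])$. Unadorned tensor products are over $\C$. Modules and comodules over a Hopf algebra are right modules and comodules unless we say otherwise. We fix $n\ge1$, $m=n+1$ and $q$ as above, and $T\subset\GL_m$ is the diagonal torus.

\section{Preliminaries}\label{sec:prelim}

\subsection{The quantum group}

Consider the algebra with generators $c_{ij}$, $1\le i,j\le m$, and relations
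\begin{equation}\label{eq:DD}
\begin{aligned}
c_{ik}c_{il}&=c_{il}c_{ik},\\
c_{ik}c_{jl}&=q\,c_{jl}c_{ik} &&(i>j,\ k\le l),\\
c_{ik}c_{jl}&=c_{jl}c_{ik}+(q-1)\,c_{jk}c_{il} &&(i>j,\ k>l).
\end{aligned}
\end{equation}
It is a bialgebra with $\Delta(c_{ij})=\sum_kc_{ik}\otimes c_{kj}$. Let $V$ be the simple comodule with basis $e_1,\dots,e_m$ and coaction $e_j\mapsto\sum_ie_i\otimes c_{ij}$. The coaction extends multiplicatively to the \emph{commutative} algebra $\Sym V$, and to the algebra $\Lambda V$ with relations $e_i^2=0$ and $e_ie_j+q\,e_je_i=0$ for $i<j$. The line $\Lambda^mV$ defines a grouplike element $d$. Inverting $d$ gives a Hopf algebra $\Oq$ with bijective antipode. For this and the following two facts, see~\cite{DD91} and~\cite[Chapters~0 and~3]{Don98}.

\begin{enumerate}[label=(Q\arabic*)]
\item\label{Q1} The lexicographically ordered monomials in the $c_{ij}$ form a basis of the algebra~\eqref{eq:DD}. Thus it is an iterated Ore extension of $\C$, and $\Oq$ is a noetherian domain of finite global dimension (see~\cite[Chapters~1 and~7]{MR01}).
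\item\label{Q2} The elements $c_{ij}^m$ are central. Sending the matrix coordinates to them identifies $\cO(\GL_m)$ with a Hopf subalgebra $Z\subset\Oq$, and sends the determinant to $d^m$. By~\ref{Q1}, $\Oq$ is free of finite rank over $Z$.
\end{enumerate}

Setting $c_{ij}=0$ for $i>j$, respectively for $i<j$, gives quotient Hopf algebras $\Oq^+$ and $\Oq^-$. They have bases of ordered monomials in the remaining generators, with the $c_{ii}$ inverted. Setting all off-diagonal generators to zero gives $\cO(T)$. Hence comodules have weights in $\Z^m$ and characters.

\begin{lemma}\label{lem:frobenius}
\begin{enumerate}[label=\textup{(\alph*)}]
\item Every simple module over $\Oq/(c_{ij}^m-\delta_{ij})$ is a one-dimensional $\cO(T)$-module.
\item The maps $\Oq\to\Oq^+\otimes\Oq^-$ and $\Oq\to\Oq^-\otimes\Oq^+$ induced by $\Delta$ are injective.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Suppose that some off-diagonal generator acts nontrivially on a simple module, and choose such a $c_{ij}$ with $|i-j|$ maximal. In each relation~\eqref{eq:DD} that commutes $c_{ij}$ past another generator, the correction term contains a generator further from the diagonal, and so acts as zero. Therefore the kernel of $c_{ij}$ is a submodule. It is nonzero because $c_{ij}^m=0$, which is a contradiction. So the action factors through $\cO(T)$.

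(b) Both maps are algebra homomorphisms. On $Z$ they are given by pullback along the multiplication maps $B^\pm\times B^\mp\to\GL_m$ of the two triangular subgroups, which are dominant. So their kernels meet $Z$ trivially. Since $\Oq$ is a domain that is finite over $Z$, each nonzero element satisfies a polynomial equation over $Z$ with nonzero constant term. Hence every nonzero ideal meets $Z$ nontrivially.
\end{proof}

\subsection{Tilting comodules}

An $\Oq$-comodule is \emph{tilting} if it is a finite direct sum of direct summands of tensor products of the $\Lambda^rV$, $0\le r\le m$, and $(\Lambda^mV)^{-1}$. This class is closed under tensor products. It is closed under duals because the multiplication $\Lambda^rV\otimes\Lambda^{m-r}V\to\Lambda^mV$ is a perfect pairing. The definition agrees with the usual one, and we use the following standard results of Donkin; see~\cite{Don96} and~\cite[\S3.3 and Appendix]{Don98}.

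\begin{enumerate}[label=(T\arabic*)]
\item\label{T1} If $M,M'$ are tilting, then $\Ext^i(M,M')=0$ for $i>0$ in the category of all comodules.
\item\label{T2} Every finite-dimensional comodule is isomorphic in the derived category to a bounded complex of tilting comodules.
\item\label{T3} Tilting comodules with equal characters are isomorphic. In particular, $M\otimes M'\cong M'\otimes M$ for tilting $M,M'$.
\end{enumerate}

Call a tilting comodule \emph{negligible} if it has no one-dimensional direct summand. The next lemma is a special case of the theory of negligible tilting modules~\cite{And92}. We include a proof for our normalization.

\begin{lemma}\label{lem:negligible}
For $0<r<m$, the comodule $\Sym^rV$ is tilting and negligible. The tensor product of a negligible tilting comodule and a tilting comodule, in either order, is negligible.
\end{lemma}

\begin{proof}
Antisymmetric tensors form a subcomodule of $V^{\otimes r}$, since they form the intersection of the kernels of the maps that multiply two adjacent factors into $\Sym^2V$. The alternating sum over all permutations of $r$ distinct basis vectors maps to a basis vector of $\Lambda^rV$ multiplied by
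\[
\gamma_r=\sum_{\pi\in\mathfrak S_r}q^{-\inv(\pi)}=\prod_{k=1}^r\frac{1-q^{-k}}{1-q^{-1}} .
\]
We have $\gamma_r\ne0$ for $r<m$ and $\gamma_m=0$. So $\Lambda^rV$ is a summand of $V^{\otimes r}$ for $r<m$. Likewise, the intersection of the kernels of the maps to $\Lambda^2V$ has a basis consisting of the sums $\sum_wq^{\inv(w)}e_w$ over the words $w$ of a given content. Such a sum maps to a monomial in $\Sym^rV$ times a Gaussian multinomial coefficient, which is nonzero for $r<m$. So $\Sym^rV$ is also a summand of $V^{\otimes r}$.

By~\ref{T3}, every indecomposable tilting comodule of dimension greater than one is therefore a summand of some $V\otimes M$. It remains to show that $V\otimes M$ has no one-dimensional summand for any finite-dimensional $M$.

Otherwise, after twisting $M$, there are comodule maps $f\colon\Lambda^mV\to V\otimes M$ and $g\colon V\otimes M\to\Lambda^mV$ with $gf\neq0$. The multiplication $\mu\colon V\otimes\Lambda^{m-1}V\to\Lambda^mV$ is perfect, so $g=\mu\circ(\id\otimes g')$ for a comodule map $g'\colon M\to\Lambda^{m-1}V$. Thus $\mu f'\ne0$ for some $f'\colon\Lambda^mV\to V\otimes\Lambda^{m-1}V$. By weights, the image of any such comodule map is spanned by a vector $\sum_ia_i\,e_i\otimes e_1\cdots\widehat{e_i}\cdots e_m$. The $e_i$ with $a_i\ne0$ span a subcomodule of $V$, so either all $a_i$ vanish or none does. Hence $\Hom(\Lambda^mV,V\otimes\Lambda^{m-1}V)$ has dimension at most one. The line of antisymmetric tensors in $V^{\otimes m}$ gives an element of this space. It is nonzero because $\gamma_{m-1}\neq0$, and it is killed by $\mu$ because $\gamma_m=0$. This contradicts $\mu f'\ne0$.
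\end{proof}

For a comodule $M$, let $M^+$ be the sum of its one-dimensional subcomodules. Let $M^0\subset M^+$ consist of the vectors killed by every map from $M$ to a one-dimensional comodule. Put
\[
s(M)=M^+/M^0 .
\]
This is an additive functor to vector spaces. It is the identity on sums of one-dimensional comodules and vanishes on negligible tilting comodules. The inclusion $M^+\otimes M'^+\subset(M\otimes M')^+$ induces a natural map
\begin{equation}\label{eq:monoidal}
s(M)\otimes s(M')\longrightarrow s(M\otimes M'),
\end{equation}
which is bijective for tilting $M,M'$ by Lemma~\ref{lem:negligible}.

\subsection{Beilinson modules}

Let $\cA_X$ be the category of graded right $\Sym V$-modules $U=\bigoplus_{i=0}^nU_i$ in quasi-coherent sheaves on $X$, concentrated in degrees $0,\dots,n$. Let $\cD_X\subset\Db(\cA_X)$ consist of the complexes with coherent cohomology. Identify $V$ with $H^0(\PP^n,\cO(1))$. The relative form of Beilinson's theorem~\cite{Bei78,Orl92} gives an equivalence
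\[
\Db(X\times\PP^n)\simeq\cD_X,
\]
compatible with Fourier--Mukai functors in the variable $X$. It takes $\cE\boxtimes\cO(-i)$ to $\cE\otimes P_i$, where $(P_i)_j=\Sym^{j-i}V$ for $i\le j\le n$ and $(P_i)_j=0$ for $j<i$. We use it without further mention.

Let $H$ be one of the Hopf algebras $\cO(T)$, $\cO(\GL_m)$, $\Oq$. Each coacts on $\Sym V$. A \emph{comodule sheaf} is a quasi-coherent sheaf with an $\cO_X$-linear coaction of $H$. Let $\cA_X^H$ be the category of $U\in\cA_X$ with coactions on the $U_i$ for which the multiplications $U_i\otimes V\to U_{i+1}$ are colinear. Let $\cD_X^H\subset\Db(\cA_X^H)$ consist of the complexes with coherent cohomology, and let $F$ be the functor that forgets the coaction. It is exact and detects zero objects. A \emph{lift} of $E\in\cD_X$ is an object $\wt E\in\cD^H_X$ with $F\wt E\cong E$. If $M$ is a comodule and $U\in\cA^H_X$, then $M\otimes U\in\cA_X^H$.

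For an $H$-\emph{module} $N$ and $U\in\cA_X$, define the \emph{twist} $U*N\in\cA_X$ to be $U\otimes N$ with the action
\[
(u\otimes y)\,x=\sum u\,x_{(0)}\otimes y\,x_{(1)}\qquad(x\in\Sym V).
\]
Twisting is exact in both variables, and $(U*N)*N'=U*(N\otimes N')$. With the coaction $\id\otimes\Delta$, the twist $U*H$ becomes an object $C(U)$ of $\cA^H_X$. The functor $C$ is right adjoint to $F$. Both are exact, so they remain adjoint on derived categories.

\begin{lemma}\label{lem:generate}
The bounded complexes of comodule sheaves with coherent cohomology are generated under shifts and cones by the objects $\cE\otimes M$, with $\cE$ coherent and $M$ a finite-dimensional comodule. The category $\cD_X^H$ is generated in the same way by the objects $\cE\otimes M\otimes P_i$. For $H=\Oq$ one may take $M$ to be tilting.
\end{lemma}

\begin{proof}
The coaction on a coherent comodule sheaf factors through a finite-dimensional subcoalgebra, so the sheaf is a module over the dual algebra. The subquotients of its radical filtration are sums of objects $\cE\otimes L$ with $L$ simple. If a coherent $U\in\cA_X^H$ vanishes in degrees below $i$, then the kernel and cokernel of $U_i\otimes P_i\to U$ vanish in degrees at most $i$. This gives the second assertion by descending induction on $i$. The last one follows from~\ref{T2}.
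\end{proof}

\section{Semisimplification and the reduction}\label{sec:reduction}

In this section $H=\Oq$.

\subsection{The functor \texorpdfstring{$S$}{S}}

Let $\cP\subset\cA_X^H$ be the full subcategory of finite direct sums of objects $I\otimes M\otimes P_i$, where $I$ is an injective quasi-coherent sheaf and $M$ is tilting.

\begin{lemma}\label{lem:model}
There are no higher extensions between objects of $\cP$, either in $\cA_X^H$ or, after applying $F$, in $\cA_X$. The functor $\Kb(\cP)\to\Db(\cA^H_X)$ is fully faithful, and its essential image contains $\cD^H_X$.
\end{lemma}

\begin{proof}
The exact functor $-\otimes P_i$ is left adjoint to the exact functor $U\mapsto U_i$. The components of an object of $\cP$ are sums of objects $I'\otimes M'$ with $I'$ injective and $M'$ tilting, by Lemma~\ref{lem:negligible}. This settles the assertion in $\cA_X$ and reduces the equivariant one to comodule sheaves.

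Choose a resolution $M'\to J^\bullet$ by cofree comodules. Then $I'\otimes J^\bullet$ is an injective resolution of $I'\otimes M'$, and the complex of maps from $I\otimes M$ to it is $\Hom_X(I,I'\otimes\Hom_H(M,J^\bullet))$. Complexes of vector spaces split, so
\begin{equation}\label{eq:ext}
\Ext^k(I\otimes M,I'\otimes M')=\Hom_X\big(I,I'\otimes\Ext^k_H(M,M')\big).
\end{equation}
This vanishes for $k>0$ by~\ref{T1}, and full faithfulness follows. Coherent sheaves on $X$ have finite injective resolutions, so the last assertion follows from Lemma~\ref{lem:generate}.
\end{proof}

By~\eqref{eq:ext} with $k=0$, the rule $s(I\otimes M)=I\otimes s(M)$ is functorial. For $U\in\cP$ put
\[
S(U)=\big(s(U_0),\dots,s(U_n)\big).
\]
By Lemma~\ref{lem:negligible}, $S(I\otimes M\otimes P_i)$ equals $I\otimes s(M)$ in position $i$ and zero elsewhere. Applying $S$ termwise, and using Lemmas~\ref{lem:generate} and~\ref{lem:model}, we obtain an exact functor
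\[
S\colon\cD^H_X\longrightarrow\Db(X)^m .
\]
It has the following two properties, the second by~\eqref{eq:monoidal}:
\begin{equation}\label{eq:S}
S(\cE\otimes P_i)=\cE\ \text{ in position }i,\qquad S(M\otimes U)\cong s(M)\otimes S(U)\quad(M\text{ tilting}).
\end{equation}

\begin{proposition}\label{prop:hom}
Let $U,U'\in\cD^H_X$, and suppose that $F\colon\Hom^\bullet(U,U')\to\Hom^\bullet(FU,FU')$ is surjective. Then this map is bijective, and so is $S\colon\Hom^\bullet(U,U')\to\Hom^\bullet(SU,SU')$.
\end{proposition}

\begin{proof}
For $U,U'\in\cP$, the space $\cH(U,U')=\Hom_{\cA_X}(FU,FU')$ has a natural comodule structure, characterized by the colinearity of the evaluation $\cH(U,U')\otimes U\to U'$. Explicitly,
\[
\cH(I\otimes M\otimes P_i,\ I'\otimes M'\otimes P_j)=\Hom_X(I,I')\otimes M'\otimes\Sym^{i-j}V\otimes M^*,
\]
which is zero for $i<j$. Its coinvariant vectors are the equivariant morphisms. Evaluation and~\eqref{eq:monoidal} give a natural map $s(\cH(U,U'))\to\Hom(SU,SU')$. It is bijective: by Lemma~\ref{lem:negligible}, on the displayed objects both sides vanish for $i\ne j$, and both equal $\Hom_X(I,I')\otimes s(M')\otimes s(M)^*$ for $i=j$.

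Now represent the given objects by bounded complexes over $\cP$, and let $\cH$ be the total Hom complex. By Lemma~\ref{lem:model} and the preceding paragraph, the three complexes
\[
\cH^{\mathrm{co}H},\qquad\cH,\qquad s(\cH)
\]
compute $\Hom^\bullet(U,U')$, $\Hom^\bullet(FU,FU')$ and $\Hom^\bullet(SU,SU')$. The natural maps from the first to the other two induce $F$ and $S$.

By hypothesis, a basis of the cohomology of $\cH$ is represented by coinvariant cocycles. They define a quasi-isomorphism $W\to\cH$, where $W$ is a bounded complex of trivial comodules with zero differential. The terms of both complexes are finite sums of tensor products of a vector space and a tilting comodule. By~\eqref{eq:ext} for a point, there are no higher extensions between such terms. Hence $W\to\cH$ is a homotopy equivalence of complexes of comodules. It follows that all three complexes have cohomology $W$, compatibly with the natural maps.
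\end{proof}

\subsection{The lifting criterion}

\begin{definition}
An object $E\in\cD_X$ is \emph{rigid} if $\Hom(E,E)=\C$ and $\Ext^i(E,E)=0$ for $i<0$ and for $i=1$.
\end{definition}

We prove the following statement in Section~\ref{sec:proof}.

\begin{theorem}[Lifting criterion]\label{thm:lift}
Let $E\in\cD_X$ be rigid.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $E$ has a lift to $\cD_X^{\cO(\GL_m)}$.
\item If there is an object $R\in\cD_X^{\cO(\GL_m)}$ with $\dim\Hom^\bullet(FR,E)=1$, then $E$ has a lift to $\cD_X^{\Oq}$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}, assuming Theorem~\ref{thm:lift}]
\emph{Lifting the kernels.} Fix $j$ and write $Y=Y_j$ and $\Phi=\Phi_j$. By Orlov's theorem~\cite{Orl97}, $\Phi$ has a kernel $K\in\cD_{Y\times X}$. The functor $\id\boxtimes\Phi$ on $\Db(Y\times Y)$ is fully faithful and takes the structure sheaf of the diagonal to $K$; see~\cite[Chapter~5]{Huy06}. Hence $\Ext^\bullet(K,K)$ is the Hochschild cohomology of $Y$. It vanishes in negative degrees, is $\C$ in degree zero, and is $H^1(\cO_Y)\oplus H^0(T_Y)$ in degree one. So $K$ is rigid by~\eqref{eq:hyp}.

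By Theorem~\ref{thm:lift}(a), $K$ is $\GL_m$-equivariant. So is its pushforward $\Phi(\cO_Y)$, and so is $\cO_y\boxtimes\Phi(\cO_Y)$ for a point $y\in Y$. The space
\[
\Hom^\bullet\big(\cO_y\boxtimes\Phi(\cO_Y),K\big)\cong\Hom^\bullet\big(\Phi(\cO_Y),\Phi(\cO_y)\big)[-\dim Y]
\]
is one-dimensional. Theorem~\ref{thm:lift}(b) now gives a lift $\wt K\in\cD^H_{Y\times X}$.

Every coherent equivariant object is a quotient of a sum of objects $\cE\otimes M\otimes P_i$ with $\cE$ locally free and $M$ finite-dimensional. Truncating such a resolution, we may represent $\wt K$ by a bounded complex of coherent equivariant objects that are locally projective as Beilinson modules. Let $p_X,p_Y$ be the projections. For a bounded complex $A$ of coherent comodule sheaves on $Y$, put
\[
\wt\Phi(A)=Rp_{X*}\big(p_Y^*A\otimes_{\cO}\wt K\big)\in\cD_X^H .
\]
Pushforwards can be computed by \v Cech complexes and so commute with $F$. Thus $F\wt\Phi\cong\Phi F$. We also have $\wt\Phi(\cE\otimes M)\cong M\otimes\wt\Phi(\cE)$. Give the objects of $\Db(Y)$ the trivial coaction, and set
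\[
\Phi'_j=S\circ\wt\Phi_j\colon\Db(Y_j)\longrightarrow\Db(X)^m .
\]

\emph{Full faithfulness and semiorthogonality.} For $A,B\in\Db(Y)$, the composite
\[
\Hom^\bullet(A,B)\longrightarrow\Hom^\bullet(\wt\Phi A,\wt\Phi B)\xrightarrow{\ F\ }\Hom^\bullet(\Phi A,\Phi B)
\]
is bijective. By Proposition~\ref{prop:hom}, both arrows are bijective and $\Phi'_j$ is fully faithful. The same proposition, applied to pairs with $\Hom^\bullet(FU,FU')=0$, shows that the images of the $\Phi_j'$ are semiorthogonal. Since $Y_j$ is connected, $\Db(Y_j)$ is not a nontrivial product of categories~\cite[Proposition~3.10]{Huy06}. As it is idempotent complete, the image of $\Phi'_j$ lies in a single factor of $\Db(X)^m$. Let $J_i$ be the set of $j$ for which this is the factor with index $i$. This proves (a).

\emph{Generation.} For $U\in\cD^H_X$ put
\[
\wt\Psi(U)=Rp_{Y*}\,\mathcal{H}om\big(\wt K,\ p_X^*U\otimes_\cO p_Y^*\omega_Y[\dim Y]\big).
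\]
Here $\mathcal{H}om$ is the sheaf of maps of Beilinson modules, with the coaction that makes evaluation colinear. For a source $\cE\otimes M\otimes P_i$ this coaction is given as in Proposition~\ref{prop:hom}, and in general one uses a presentation by such objects. The adjunction map $p_Y^*Rp_{Y*}\to\id$, the evaluation, and the trace $R\Gamma(Y,\omega_Y)[\dim Y]\to\C$ compose to a morphism
\[
\wt\Phi\wt\Psi(U)\longrightarrow U
\]
in $\cD^H_X$. Its image under $F$ is the usual counit for $\Phi$ and its right adjoint.

Suppose that the images of the $\Phi_j$ generate. Replace $U$ by the cone of this morphism for $j=r$, then do the same for $j=r-1$, and so on. After $r$ steps the underlying object is orthogonal to all the images, so the last cone is zero. By Lemma~\ref{lem:generate} applied to $\wt\Psi_j$ of the successive cones, $U$ lies in the triangulated category generated by the objects $M\otimes\wt\Phi_j(\cE)$ with $M$ tilting. By~\eqref{eq:S}, $S(U)$ lies in the category generated by the images of the $\Phi'_j$. Taking $U=\cE\otimes P_i$ proves (b).
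\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:exc}, \ref{cor:cancel} and~\ref{cor:surface}]
An exceptional collection on $X$ gives one on $X\times\PP^n$ that is $n+1$ times as long, by taking box products with $\cO,\dots,\cO(n)$. This preserves fullness and line bundles. Conversely, an exceptional object is a fully faithful functor from the derived category of a point. So Theorem~\ref{thm:main} gives parts (a) and (c) of Corollary~\ref{cor:exc}.

For part (b), a line bundle on $X\times\PP^n$ has the form $L\boxtimes\cO(a)$. In the proof above, choose its lift to be $L\otimes U_a$, where $U_a$ is a lift of the exceptional object $\cO(a)$ on $\PP^n$. By Proposition~\ref{prop:hom} for a point, $S(U_a)$ is exceptional, hence a shift of $\C$ in one position. Therefore $S(L\otimes U_a)=L\otimes S(U_a)$ is a shift of $L$, and the collections obtained on $X$ consist of line bundles up to shift.

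The first assertion of Corollary~\ref{cor:cancel} is the case $r=1$ of Theorem~\ref{thm:main}. For the second, the equivalence decomposes $\Db(X\times\PP^n)$ into $n+1$ copies of $\Db(Y)$. Each of the $n+1$ sets $J_i$ is nonempty by Theorem~\ref{thm:main}(b), so each has one element. The corresponding functor $\Phi'_j$ is an equivalence.

In Corollary~\ref{cor:surface}, the surface has a full exceptional collection of line bundles by Corollary~\ref{cor:exc}(b). In the resulting collection of box products, every base class occurs exactly $n+1$ times. So the result of Lin and Zhang quoted in the introduction applies.
\end{proof}

\section{Twists of rigid objects}\label{sec:twists}

For the rest of the paper, $E\in\cD_X$ is rigid and $H$ is one of $\cO(T)$, $\cO(\GL_m)$, $\Oq$. In each case $H$ is finite and free over a central Hopf subalgebra $Z=\cO(G)$ with $G$ connected: take $Z=H$ in the first two cases and use~\ref{Q2} in the third. For $g\in G$ with maximal ideal $\mathfrak m_g\subset Z$, put $H_g=H/\mathfrak m_gH$.

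For an $H$-module $N$ put $\omega(N)=\Hom(E,E*N)$. Call $N$ \emph{good} if the evaluation map
\[
\ev_N\colon E\otimes\omega(N)\longrightarrow E*N
\]
is an isomorphism. The functor $\Hom(E,-)$ commutes with direct sums of uniformly bounded complexes, so $N$ is good exactly when $E*N$ is a direct sum of copies of $E$.

\begin{lemma}\label{lem:good}
Direct sums, direct summands, extensions and tensor products of good modules are good. If $N'\subset N$ are both good, then so is $N/N'$.
\end{lemma}

\begin{proof}
Sums and summands are clear from the naturality of $\ev$. For extensions use $\Ext^1(E,E)=0$, and for tensor products use $E*(N\otimes N')=(E*N)*N'$.

In the last assertion, $E*N'\to E*N$ is obtained by tensoring $E$ with the linear map $f\colon\omega(N')\to\omega(N)$. Its cone is
\[
E*(N/N')\cong(E\otimes\ker f)[1]\oplus(E\otimes\coker f).
\]
As a complex of sheaves, the left side is a direct sum of copies of $E$. So it has no cohomology below the lowest degree in which $E$ has cohomology. This forces $\ker f=0$.
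\end{proof}

\begin{proposition}\label{prop:good}
Every $H$-module is good.
\end{proposition}

\begin{proof}
Let $\Omega=\{g\in G: H_g\text{ is good}\}$.

\emph{Step 1: $\Omega$ is open, and $H$ is good if $\Omega=G$.} The action of $Z$ makes $E*H$ a bounded complex with coherent cohomology on $X\times G$. Its derived fibre at $g$ is $E*H_g$. Since $X$ is projective, $Q=\RHom(E,E*H)$ is a perfect complex on $G$ with derived fibres $\RHom(E,E*H_g)$.

If $g\in\Omega$, the fibre of $Q$ at $g$ has no cohomology in negative degrees or in degree one. A minimal free resolution at $g$ then shows that near $g$ the complex $Q$ is the sum of the free module $H^0(Q)$ and a complex of free modules in degrees at least two. The evaluation map $E\otimes H^0(Q)\to E*H$ is thus defined near $g$, and its derived fibre at $g$ is the isomorphism $\ev_{H_g}$. The support of its cone is closed and misses $X\times\{g\}$. By properness it misses $X\times\Omega'$ for a neighbourhood $\Omega'$ of $g$. Taking fibres gives $\Omega'\subset\Omega$. If $\Omega=G$, the evaluation map is defined and is an isomorphism over all of $G$, so $H$ is good.

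\emph{Step 2: $\Omega$ is closed under multiplication.} The map
\[
H\otimes H\longrightarrow H\otimes H,\qquad a\otimes b\longmapsto(a\otimes1)\Delta(b),
\]
is bijective. It is $H$-linear if $H$ acts on the second factor of the source and diagonally on the target. It is semilinear over $Z\otimes Z$ for the automorphism $(x,y)\mapsto(x,xy)$ of $G\times G$. It therefore identifies the module $H_g\otimes H_h$ with a direct sum of $\dim H_g>0$ copies of $H_{gh}$. Now apply Lemma~\ref{lem:good}.

\emph{Step 3: conclusion.} Suppose that $1\in\Omega$. Then $\Omega$ is open and dense, so $G=\Omega\cdot\Omega=\Omega$ and $H$ is good. Hence all projective modules are good. Since $H$ has finite global dimension, all modules are good by the last part of Lemma~\ref{lem:good}.

If $H$ is commutative, then $H_1$ is the trivial module, so $1\in\Omega$. This proves the proposition for $\cO(T)$ and $\cO(\GL_m)$. If $H=\Oq$, then by Lemma~\ref{lem:frobenius}(a) the module $H_1$ is an iterated extension of $\cO(T)$-modules. These are good by the case just proved, so again $1\in\Omega$.
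\end{proof}

\section{The coalgebra of a rigid object}\label{sec:coalgebra}

\subsection{Construction}

By Proposition~\ref{prop:good} and the vanishing of $\Ext^{\pm1}(E,E)$, the functor $\omega$ is exact. It commutes with direct sums. It is monoidal through the isomorphisms
\[
\omega(N)\otimes\omega(N')\longrightarrow\omega(N\otimes N'),\qquad f\otimes f'\longmapsto(f*N')\circ f' .
\]
The comultiplication and counit of $H$ are maps of right modules. Hence
\[
\Gamma=\omega(H)
\]
is a coalgebra. Left multiplication on $H$ makes $\Gamma$ a left $H$-module, and $\Delta(h\gamma)=\Delta(h)\Delta(\gamma)$. Exactness gives $\omega(N)=N\otimes_H\Gamma$. A quotient Hopf algebra $H'$ of $H$ gives a quotient coalgebra $\omega(H')$ of $\Gamma$.

Choose a line bundle $L$ and indices $i,k$ such that $W=\Ext^k(L\otimes P_i,E)$ is nonzero. Since $(E*H)_i=E_i\otimes H$, applying $\Ext^k(L\otimes P_i,-)$ to $\ev_H$ gives an isomorphism of left $H$-modules
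\begin{equation}\label{eq:rank}
W\otimes\Gamma\cong W\otimes H .
\end{equation}
Thus $\Gamma$ is finitely generated and projective.

For $R\in\cD^H_X$, the coaction is a morphism $\rho_R\colon FR\to FR*H$. The rule $f\mapsto(f*H)\circ\rho_R$ defines a map
\begin{equation}\label{eq:coaction}
\Ext^k(FR,E)\longrightarrow\Ext^k(FR,E*H)\cong\Gamma\otimes\Ext^k(FR,E).
\end{equation}
The coassociativity and counit axioms for $\rho_R$ make $\Ext^k(FR,E)$ a finite-dimensional left $\Gamma$-comodule. This structure is natural in $R$ and compatible with passage to quotients of $H$.

\begin{lemma}\label{lem:grouplike}
If $\Gamma$ has a grouplike element, then $E$ has a lift to $\cD^H_X$.
\end{lemma}

\begin{proof}
We use the following standard fact~\cite[\S1]{Orl97}. A finite complex $C^0\to\dots\to C^N$ in a triangulated category with $\Hom(C^j,C^k[-r])=0$ for $j<k$ and $r>0$ has a convolution, and this convolution is unique up to isomorphism. We normalize it so that $C^0$ contributes in degree zero.

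A grouplike element is a morphism $\rho\colon E\to E*H$ that is coassociative and counital in the derived category. Put $C^j=C(E*H^{\otimes j})$, so that $FC^j=E*H^{\otimes(j+1)}$. Define $C^j\to C^{j+1}$ as the alternating sum of the map induced by $\rho$ and the $j+1$ maps induced by $\Delta$. These are morphisms in $\Db(\cA^H_X)$: the last one is the unit of the adjunction, and the others are in the image of $C$. By coassociativity we get a complex. For $r>0$,
\[
\Hom(C^j,C^k[-r])=\Hom\big(E*H^{\otimes(j+1)},\,(E*H^{\otimes k})[-r]\big)=0,
\]
because both twists are sums of copies of $E$. So $C^0\to\dots\to C^N$ has a convolution $\wt C$.

The counit on the last tensor factor contracts the augmented complex $E\to FC^0\to FC^1\to\cdots$. Hence $FC^0\to\dots\to FC^N$ is the tensor product of $E$ with a complex of vector spaces whose cohomology is $\C$ in degree $0$, some space $W'$ in degree $N$, and zero otherwise. By uniqueness of convolutions,
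\[
F\wt C\cong E\oplus(E\otimes W')[-N].
\]
If $E$ has cohomology in degrees $[a,b]$ and $N>b-a$, then the truncation $\tau_{\le b}\wt C$ is a lift of $E$.
\end{proof}

\begin{lemma}\label{lem:classical}
If $H=\cO(G)$ with $G=T$ or $G=\GL_m$, then $\Gamma$ is a free $H$-module generated by a grouplike element.
\end{lemma}

\begin{proof}
By~\eqref{eq:rank}, $\Gamma$ is a line bundle on $G$, and $G$ has trivial Picard group. Choose a generator $\gamma$, scaled so that its counit is $1$. Since $\Gamma\otimes\Gamma\cong(H\otimes H)\otimes_H\Gamma$, the element $\Delta(\gamma)$ generates $\Gamma\otimes\Gamma$. So $\Delta(\gamma)=u\cdot(\gamma\otimes\gamma)$ for a unit $u$ on $G\times G$. Every such unit is a scalar multiple of a character. The counit axioms give $u(g,1)=u(1,g)=1$, so $u=1$.
\end{proof}

\subsection{Highest weights}

Now let $H=\Oq$, and put $\Gamma^\pm=\omega(\Oq^\pm)$ and $\Gamma^0=\omega(\cO(T))$. Fix a grouplike generator $\gamma$ of $\Gamma^0$. For $\lambda\in\Z^m$ write $c^\lambda=\prod_ic_{ii}^{\lambda_i}$. The elements $c^\lambda\gamma$ form a basis of $\Gamma^0$ consisting of grouplike elements. Therefore left $\Gamma^0$-comodules are $\Z^m$-graded vector spaces, and every finite-dimensional left $\Gamma$-comodule $W$ has weight spaces $W_\lambda$ and a character $\ch W=\sum_\lambda\dim(W_\lambda)\,t^\lambda$. Fix a total group order on $\Z^m$ in which the standard basis vectors satisfy $\varepsilon_1<\dots<\varepsilon_m$.

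\begin{proposition}\label{prop:highest}
In a simple left $\Gamma$-comodule, the weight space of the greatest weight is one-dimensional, and this weight determines the comodule up to isomorphism. The same holds for the least weight.
\end{proposition}

\begin{proof}
The left and right coactions of $\Gamma^0$ give a bigrading $\Gamma^+=\bigoplus\Gamma^+_{\lambda,\nu}$. It makes $\Gamma^+$ a bigraded module over $\Oq^+$, where $c_{ij}$ has bidegree $(\varepsilon_i,\varepsilon_j)$. Assign to the bidegree $(\lambda,\nu)$ the height $\sum_kk(\nu_k-\lambda_k)$. The algebra $\Oq^+$ has nonnegative heights, and its part of positive height is the kernel $J$ of $\Oq^+\to\cO(T)$.

The module $\Gamma^+$ is finitely generated by~\eqref{eq:rank}, and $\Gamma^+/J\Gamma^+=\Gamma^0$. By the graded Nakayama lemma, $\Gamma^+$ is generated by a lift of $\gamma$ of bidegree $(0,0)$. Consequently $\Gamma^+_{\lambda,\nu}=0$ unless $\nu\ge\lambda$, and $\Gamma^+_{\lambda,\lambda}$ maps isomorphically onto $\C c^\lambda\gamma$. The same argument applies to $\Gamma^-$ with the inequality reversed.

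Let $W$ be a finite-dimensional left $\Gamma$-comodule and $w\in W_\lambda$. The $\Gamma^\pm$-coaction sends $w$ into $\bigoplus_\nu\Gamma^\pm_{\lambda,\nu}\otimes W_\nu$. By the previous paragraph, it sends $w$ into
\[
\Gamma^+\otimes(\C w+W_{>\lambda}),\qquad\text{respectively}\qquad\Gamma^-\otimes(\C w+W_{<\lambda}).
\]
Suppose that $\lambda$ is the greatest weight of $W$. Then the iterated coaction sends $w$ into $\Gamma^+\otimes\Gamma^-\otimes(\C w+W_{<\lambda})$. The map $\Gamma\to\Gamma^+\otimes\Gamma^-$ is injective, by Lemma~\ref{lem:frobenius}(b) and the exactness of $\omega$. Hence the subcomodule generated by $w$ is contained in $\C w+W_{<\lambda}$.

If $W$ is simple, this gives $W_\lambda=\C w$. Let $W'$ be another simple comodule with greatest weight $\lambda$, and let $0\ne w'\in W'_\lambda$. The subcomodule of $W\oplus W'$ generated by $(w,w')$ has a one-dimensional $\lambda$-weight space. It is therefore a proper subcomodule that surjects onto both summands, so $W\cong W'$. For least weights, exchange $\Gamma^+$ and $\Gamma^-$.
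\end{proof}

\section{Proof of the lifting criterion}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:lift}]
Part (a) follows from Lemmas~\ref{lem:classical} and~\ref{lem:grouplike}.

For part (b), let $\Gamma$ be the coalgebra attached to $E$ and $\Oq$. For $R'\in\cD_X^{\cO(T)}$, the spaces $\Ext^k(FR',E)$ are $\Gamma^0$-comodules by~\eqref{eq:coaction}. Put
\[
\chi(R')=\sum_k(-1)^k\ch\Ext^k(FR',E)\in\Z[t_1^{\pm1},\dots,t_m^{\pm1}].
\]
This is additive on exact triangles. Both $\cO(\GL_m)$ and $\Oq$ have $\cO(T)$ as a quotient, with the same coaction on $\Sym V$. So $\chi$ is defined on both equivariant categories. By hypothesis, $\chi(R)=\pm t^\lambda$ for some $\lambda\in\Z^m$.

By Lemma~\ref{lem:generate}, $\chi(R)$ is an integral combination of terms $\chi(\cE\otimes M\otimes P_i)$, with $M$ a representation of $\GL_m$. Such a term depends on $M$ only through its character, and does so additively. The character of $M$ is a symmetric Laurent polynomial. It is thus an integral combination of characters of $\Oq$-comodules, namely of tensor products of the $\Lambda^rV$ and $(\Lambda^mV)^{-1}$. Hence $\chi(R)$ is an integral combination of values of $\chi$ on objects of $\cD^{\Oq}_X$. By~\eqref{eq:coaction}, these values are integral combinations of characters of finite-dimensional left $\Gamma$-comodules. Passing to composition factors, we obtain
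\[
\pm t^\lambda=\sum_{a=1}^{N}n_a\ch W_a,\qquad n_a\in\Z\setminus\{0\},\quad N\ge1,
\]
with pairwise non-isomorphic simple comodules $W_a$.

By Proposition~\ref{prop:highest}, the greatest weights of the $W_a$ are distinct. The largest of them cannot cancel in the sum, so it equals $\lambda$. In the same way, the smallest of their least weights equals $\lambda$. Thus $W_1$ has no weight other than $\lambda$, and it is one-dimensional by Proposition~\ref{prop:highest}. A one-dimensional comodule is given by a grouplike element of $\Gamma$. Lemma~\ref{lem:grouplike} provides the lift.
\end{proof}

Together with Section~\ref{sec:reduction}, this proves Theorem~\ref{thm:main} and its corollaries.

\begin{remark}
Condition~\eqref{eq:hyp} is used only to make the kernels rigid, and Corollaries~\ref{cor:exc} and~\ref{cor:surface} involve no such condition. It cannot simply be omitted from Theorem~\ref{thm:main}: take $X$ to be a point and $Y_1=\PP^n$. We do not know whether the second assertion of Corollary~\ref{cor:cancel} holds for all $Y$.
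\end{remark}

\end{document}
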